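\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cr}{\mathrm{cr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\noindent{\Large\bfseries Crossing numbers of graphs on surfaces to second order}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.}
For a graph with $n$ vertices and $m$ edges, put $\Lambda=\log\min\{mg/n^2,\ (m/g)\log^2(m/g)\}$. We prove that every drawing of the graph on a surface of genus $g$ has at least $\frac{m^2}{4\pi^2g}(\Lambda-C)^2$ crossings once $\Lambda$ exceeds an absolute constant $C$. We then construct drawings which show that only the value of $C$ can be improved. This determines the crossing number of $K_n$ up to a bounded error inside the square, for all $3\le g\le n^2/10$. At this precision the answer contains an iterated logarithm, and it has a phase transition at genus $n\log n$.

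\section{Introduction}

The crossing lemma~\cite{ACNS,Leighton} says that a graph with $n$ vertices and $m\ge4n$ edges needs $\Omega(m^3/n^2)$ crossings in the plane. For complete graphs the exact planar answer, the Harary--Hill formula, has recently been proved~\cite{OpenAI,Balko}. Adding handles to the surface saves crossings, and this paper measures how many. We write $\Cr_g(G)$ for the least number of crossings in a drawing of $G$ on the closed orientable surface of genus $g\ge1$.

\subsection{Lower bounds: a crossing lemma with bounded error}

Shahrokhi, S\'ykora, Sz\'ekely and Vrt'o~\cite{SSSV} proved that $\Cr_g(G)=\Omega(\min\{m^3/n^2,m^2/g\})$ when $m\ge\max(8n,64g)$, and that $\Cr_g(G)=O(m^2\log^2g/g)$ for $g\ge2$. Hubard, de Mesmay and Parlier~\cite{HMP} showed that the logarithms are necessary. Their theorem gives
\[
\Cr_g(G)\ge B(\eps)\frac{m^2\log^2g}{g}\qquad\text{when }\ m\ge10^6\max\Big(n^{3/2},\,ng,\,\frac{n^2}{g^{1/2-\eps}}\Big).
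\]
They left open the range of $m$ in which such a bound holds, the phase transitions, and the exact constants. For systems of curves, bounds of the same shape are proved up to constant factors in~\cite{HP,BJP}.

For $m\ge3g$, define
\[
\Lambda=\Lambda(n,m,g)=\log\min\Big\{\frac{mg}{n^2},\ \frac mg\log^2\frac mg\Big\}.
\]

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every graph $G$ with $n$ vertices, $m\ge3g$ edges and $\Lambda\ge C$ satisfies
\[
\Cr_g(G)\ge\frac{m^2}{4\pi^2g}(\Lambda-C)^2 .
\]
\end{theorem}

The hypotheses of~\cite{HMP} imply $\Lambda\ge\frac12\log g$, so for large $g$ this contains their theorem. The main point here is the accuracy. By Theorem~\ref{upper} below, the bound is sharp in its leading constant and also in the term $2\log\log(m/g)$ contained in $\Lambda$.

The proof is a coding argument. We triangulate the surface and encode each edge by its left and right turns. The cost of a turn depends on the position of the edge among its neighbours, and the total cost can be expressed through the number of crossings. Kraft's inequality then bounds the average cost from below. This yields one of the two copies of $\log\log(m/g)$.

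For the second copy, we show that a drawing which nearly attains this first bound behaves locally like the geodesics of a hyperbolic surface. This allows us to cut its edges and splice the halves into new paths with about $\log(m/g)$ different costs. Kraft's inequality applies to all these paths together, which gains the missing factor.

Sorting the arcs of a curve along the sides of a cell decomposition in order to count curves is an idea used by Torkaman~\cite{Torkaman}, who bounds entropy in terms of self-intersection. Our cost function comes from the limit shape of random partitions~\cite{Vershik}. The factor $\pi^2$ is the one in the self-intersection number of the Liouville current, which Aougab and Souto~\cite{AS} used to count curve types.

\subsection{Upper bounds: geodesics and random handles}

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that, whenever $\max(3g,n^2/g)\le m\le\binom n2$, some graph $G$ with $n$ vertices and $m$ edges satisfies
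\[
\Cr_g(G)\le\frac{m^2}{4\pi^2g}(\Lambda+C)^2 .
\]
\end{theorem}

As in~\cite{Moon,Elkies,HMP}, we place vertices at random and draw edges along geodesics. We also keep about $g/\Lambda$ handles in reserve, which changes the error term only by a constant. Some of them serve as random shortcuts, and others allow one vertex to be present at several points of the surface.

\begin{corollary}\label{complete}
For $3\le g\le n^2/10$,
\[
\Cr_g(K_n)=\frac{n^4}{16\pi^2g}\times
\begin{cases}
\big(\log g+O(1)\big)^2&\text{if }g\le n\log n,\\[3pt]
\big(\log\frac{n^2}g+2\log\log\frac{n^2}g+O(1)\big)^2&\text{if }g\ge n\log n.
\end{cases}
\]
More generally, for fixed $\eta>0$, every graph $G$ with $m\ge\max(\eta n^2,3g)$ edges satisfies $\Cr_g(G)=\frac{m^2}{4\pi^2g}(\Lambda+O_\eta(1))^2$.
\end{corollary}

Thus the transition for $K_n$ occurs at genus $n\log n$. The leading term alone would place it at genus $n$.

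\begin{remark}
Theorem~\ref{main} and the formula for $K_n$ also hold on the non-orientable surface with $\gamma\ge8$ crosscaps, with $g=\gamma/2$. For the lower bound, lift the drawing to the orientation cover, which has genus $\gamma-1$. The numbers of vertices, edges and crossings all double. For the upper bound, add crosscaps to a drawing of genus $\lfloor(\gamma-1)/2\rfloor$.
\end{remark}

\begin{remark}
We do not determine the bounded term, and our constants are not explicit. When $\Lambda$ is bounded, Theorem~\ref{main} gives nothing and one should use the lower bound of~\cite{SSSV}.
\end{remark}

\section{Preliminaries}

Graphs are simple, logarithms are natural, and implied constants are absolute. In a drawing with the least number of crossings, no edge crosses itself or an adjacent edge. So if we keep $m_0$ random edges, each crossing survives with probability at most $(m_0/m)^2$. If we keep $n_0$ random vertices, it survives with probability at most $(n_0/n)^4$.

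Attaching a tube to a possibly disconnected orientable surface, compatibly with the orientation, raises the total genus by at most one. With one tube we can join two vertices by a new edge, or identify them, without creating crossings. Connected sums do not change the total genus.

We use three standard facts from information theory~\cite{CT}. Kraft's inequality says that, for a random sequence of letters, the probabilities of a prefix-free family of initial words add up to at most $1$. The chain rule writes the relative entropy of two random sequences as the sum of the expected relative entropies of their steps. Pinsker's inequality bounds the total variation distance by the square root of the relative entropy.

Finally, on a closed hyperbolic surface of area $A$, connected or not, take two geodesic segments of lengths $r,r'$ with independent uniform starting points and directions. By Poincar\'e's formula~\cite{Santalo}, their expected number of crossings is
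\begin{equation}\label{poincare}
\frac{2rr'}{\pi A}.
\end{equation}

\section{The lower bound}

Most of the work concerns graphs with few vertices.

\begin{proposition}\label{core}
There is an absolute constant $C$ with the following property. If $G$ has $m$ edges, $L=\log(m/g)\ge C$, and $G$ has at most $g/L$ vertices, then
\[
\Cr_g(G)\ge\frac{m^2}{4\pi^2g}(L+2\log L-C)^2 .
\]
\end{proposition}

Until this is proved, we fix such a graph with $L$ large, and a drawing with $\kappa=\Cr_g(G)$ crossings. Put $\mu=2\pi\sqrt{g\kappa}/m$. We may assume that $\mu\le L+2\log L$.

\subsection{Routes and their costs}

Split each vertex into vertices of degree at most $mL/g$, keeping consecutive edges together. This creates no crossings and adds at most $3g/L$ vertices. After adding isolated vertices we have exactly $N=\lfloor4g/L\rfloor$ vertices. Set
\[
M=2m,\qquad H=\log\frac MN=L+\log L+O(1),\qquad t=\frac{2\pi^2g}{mL}.
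\]
Note that $tM=\Theta(g/L)$ and $g/t=\Theta(ML)$.

Next to each vertex, remove an open disk whose closure meets the drawing only in that vertex. Mark another point on each boundary circle, and triangulate the surface with the marked points as corners. Each boundary circle is one side of a triangle, and Euler's formula gives $F=4g-4+3N$ triangles. A \emph{gate} is a side of a triangle, viewed as a way into that triangle. There are $3F$ gates.

Consider paths that enter through a boundary side and leave each triangle by one of its two other sides, that is, by turning left or right. Such a path is a \emph{route} if it ends by leaving through a boundary side. It is a \emph{stem} if it stops at a gate, before the next turn. A bar denotes reversal. Cutting a route $a$ at one of its turns writes it as $a=h\bar k$, where $h$ and $k$ are stems ending at two different gates of one triangle. We call $(h,k)$ a \emph{passage} of $a$. Conversely, any two such stems form a route. Up to homotopy, the oriented edges of the graph give a set $\cE$ of $M$ distinct routes, closed under reversal.

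The stems ending at a given gate are ordered from left to right. To compare two of them, follow them backwards to the triangle where they merge; the one that turned left there is on the left. Give each passage $(h,k)$ of $\cE$ with $h$ ending at this gate an interval of length $t$, and lay these intervals end to end in the order of the stems $h$. The intervals with the same stem form a \emph{block}, of length at most $2\pi^2<20$. Place them so that they fill $[-tn_-,tn_+]$, where $n_-$ and $n_+$ count the passages turning left and right.

On each block, let $s(x)$ be the proportion of its passages that turn right. Put $s=0$ to the left of all blocks and $s=1$ to their right. With $\sigma(x)=\log(1+e^x)$, define
\[
\alpha(x)=\int_{-\infty}^xs,\qquad\beta(x)=\int_x^\infty(1-s),\qquad\eps(x)=\alpha(x)-\sigma(x)=\beta(x)-\sigma(-x).
\]
The last equality holds because $\alpha(x)-\beta(x)=x=\sigma(x)-\sigma(-x)$. These functions depend on the gate, which will be clear from the context.

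Each interior side has a \emph{shear} $z$. Among the crossings of this side by $\cE$ in a given direction, count those preceded by a left turn, subtract the number followed by a left turn, and multiply by $t$. Since $\cE$ is closed under reversal, both directions give the same value. For boundary sides put $z=0$.

Every stem $h$ now receives a \emph{position} $x(h)$. A stem without turns receives the midpoint of its block, or $0$ if it has no block. Each turn updates the position by the rule
\begin{equation}\label{rule}
x\mapsto z-\beta(x)\quad\text{(left)},\qquad x\mapsto z+\alpha(x)\quad\text{(right)},
\end{equation}
where $z$ is the shear of the exit side. At the next gate, the passages that have just turned left lie to the left of $z$ and the others lie to its right, each group in its previous order. As $\alpha$ and $\beta$ are affine on blocks, induction shows that \emph{the position of a stem of a route in $\cE$ is the midpoint of its block}. The position of a passage $(h,k)$ is $x(h)$.

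The \emph{cost} $c(x)$ of a turn at position $x$ is $\sigma(x)$ for a left turn and $\sigma(-x)$ for a right turn. Let $\ell(a)$ be the total cost of a route $a$, and let $\lambda(a)=\frac12(\ell(a)+\ell(\bar a))$. The two values of $e^{-c(x)}$ add up to $1$, so they define a random walk from each boundary side. Kraft's inequality and convexity give
\begin{equation}\label{kraft}
\sum_ae^{-\lambda(a)}\le\sum_ae^{-\ell(a)}\le N,
\end{equation}
where the sums run over \emph{all} routes. By Jensen's inequality, the mean cost over $\cE$ is at least $H$. This holds for any way of assigning probabilities to the two turns after each stem.

\begin{lemma}\label{budget}
The mean cost over $\cE$ is at most
\[
B:=\frac1{tM}\sum_{\rm gates}\int_{\mathbb R}\big(\sigma(x)-xs(x)\big)\,dx,
\qquad\text{and}\qquad B\le\frac L2+\frac{\mu^2}{2L}+O(1).
\]
\end{lemma}

\begin{proof}
The integrand equals $(1-s(x))\sigma(x)+s(x)\sigma(-x)$. It is nonnegative, and convex on each block. So the total cost of the passages in a block is at most $1/t$ times its integral over the block. This proves the first claim.

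At a given gate, let $V=\iint_{x<y}s(x)(1-s(y))\,dx\,dy$. Then
\[
V=\int_{-tn_-}^{tn_+}s(x)(\alpha(x)-x)\,dx=\frac{(tn_+)^2}2-\int_{-tn_-}^{tn_+}xs(x)\,dx=\int_{\mathbb R}x\,(1_{x>0}-s(x))\,dx .
\]
Since $\sigma(x)=\sigma(-|x|)+x1_{x>0}$ and $\int\sigma(-|x|)\,dx=\pi^2/6$, the integral in the statement equals $\pi^2/6+V$.

Two passages in different blocks contribute $t^2$ to $V$ if the left one turns right and the right one turns left, and nothing otherwise. In the first case, the corresponding lifts of edges to the universal cover have interlaced endpoints, so they cross. Up to deck transformations, there are at most $\kappa$ crossing pairs of lifts. Each arises in this way at most twice, once at each end of the common part of the two routes.

Two passages in the same block that turn differently contribute $t^2/2$. They come from two edges leaving the same vertex, and each such pair of edges is counted once. There are at most $MmL/(2g)$ such pairs. Hence
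\[
B\le\frac{\pi^2F}{2tM}+\frac{2t\kappa}M+\frac{tmL}{4g}=\frac L2+\frac{\mu^2}{2L}+O(1).\qedhere
\]
\end{proof}

Our assumption on $\mu$ gives $B\le H+\log L+O(1)$. We must now raise the lower bound on the mean cost from $H$ to $H+\log L-O(1)$.

\subsection{The drawing is nearly hyperbolic}

Call a quantity \emph{negligible} if, for large $L$, it is at most $ML^{1-\delta}$ with an absolute constant $\delta>0$. From now on $K$ is a parameter with
\[
K_0\le K\le2\log\log L,
\]
where $K_0$ is a large absolute constant. A negligible quantity stays negligible when multiplied by a power of $\log L$, and in particular by $e^{O(K)}$. At each gate, let $\zeta(x)=\sup_{|y-x|\le\log L}|\eps(y)|$.

\begin{lemma}\label{stable}
(a) The sum of $\zeta(x(h))$ over all passages $(h,k)$ of $\cE$ is negligible.

(b) The passages of $\cE$ with $|x(h)|>K-1$ have total cost $O(MLKe^{-K})$.
\end{lemma}

\begin{proof}
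Put $\theta=L^{-1/2}$ and, at each gate, $\phi(x)=-\theta\int_0^x\operatorname{sgn}\eps$. Consider new costs, in which the position of a stem of $\cE$ is replaced by the mean of $\psi(x)=x+\phi(x)$ over its block. The new mean cost is still at least $H$. By convexity, it is at most $\frac1{tM}\sum\int(\sigma(\psi)-\psi s)$.

We have $|\phi(x)|\le\theta|x|\le|x|/2$ and $\sigma''(y)\le e^{-|y|}$. Taylor's formula therefore gives, at each gate,
\[
\int(\sigma(\psi)-\psi s)-\int(\sigma-xs)\le\int\phi\,(\sigma'-s)+\frac{\theta^2}2\int x^2e^{-|x|/2}\,dx=-\theta\|\eps\|_1+16\theta^2 .
\]
In the last step we integrated by parts, using $\eps'=s-\sigma'$ and the exponential decay of $\eps$. Hence $\theta\sum\|\eps\|_1\le tM(B-H)+48F\theta^2$. Since $\eps$ is $1$-Lipschitz, we also have $\|\eps\|_\infty^2\le\|\eps\|_1$. With the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{small}
\sum_{\rm gates}\|\eps\|_1=O(gL^{-1/2}\log L),\qquad\sum_{\rm gates}\|\eps\|_\infty=O(gL^{-1/4}\log L).
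\end{equation}

For (a), put $w=\log L$ and define $\zeta^+$ like $\zeta$, with radius $2w$. The sum in question is at most $\frac1t\sum\int\zeta^+$. We have $|\eps(y)|\le\beta(y)+e^{-y}$, and the right side is decreasing. So for $x\ge3w$,
\[
\zeta^+(x)\le\beta(x-2w)+e^{-(x-2w)}\le|\eps(x-2w)|+2e^{-(x-2w)} .
\]
The case $x\le-3w$ is symmetric. Thus $\int\zeta^+\le6w\|\eps\|_\infty+2\|\eps\|_1+4/L$, and (a) follows from~\eqref{small}.

For (b), the blocks concerned lie outside $[-y,y]$, where $y=K-11$. We have
\[
\int_y^\infty(\sigma-xs)=\int_y^\infty\sigma(-x)\,dx+y\beta(y)+\int_y^\infty\beta\le(y+2)e^{-y}+y\|\eps\|_\infty+\|\eps\|_1,
\]
and symmetrically on the left. Sum over the gates, use~\eqref{small} and $e^{-K}\ge\log^{-2}L$, and divide by $t$.
\end{proof}

Setting $\eps=0$ in~\eqref{rule} gives the \emph{ideal rule}
\[
x\mapsto z-\sigma(-x)\quad\text{(left)},\qquad x\mapsto z+\sigma(x)\quad\text{(right)}.
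\]
It comes from the hyperbolic structure with shear coordinates $z$, but we only need the formulas. Starting from the same initial positions, it defines an \emph{ideal position} $\xi(h)$ for each stem, an \emph{ideal cost} $\ell_0$, and an \emph{ideal walk}.

For a given turn, the ideal rule is the increasing map $x\mapsto z+x\mp c(x)$, and $\mp c$ is decreasing. So it reduces the distance between two positions $x,y$ by exactly $|c(x)-c(y)|$. The rule~\eqref{rule} differs from it by $|\eps(x)|$. Hence, if two sequences of positions $x_i,y_i$ follow the same turns under~\eqref{rule}, then
\begin{equation}\label{contract}
\sum_i|c(x_i)-c(y_i)|\le|x_0-y_0|+\sum_i|\eps(x_i)|+\sum_i|\eps(y_i)| .
\end{equation}
The last sum can be omitted if $y_i$ follows the ideal rule instead. With Lemma~\ref{stable}(a), this shows that
\begin{equation}\label{ideal}
\sum_{\text{passages }(h,k)\text{ of }\cE}\big|c(x(h))-c(\xi(h))\big|\quad\text{is negligible.}
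\end{equation}
We will also use that $|c'|\le c$ everywhere, and that
\begin{equation}\label{mincost}
e^{-K-2}\le|c'(x)|\le c(x)\le K+2\qquad\text{for }|x|\le K+1 .
\end{equation}

\subsection{Splicing routes}

Call $a\in\cE$ \emph{ordinary} if each of $a$ and $\bar a$ has cost at least $H-\log L$ and has at least $L/(4K)$ passages with $|x(h)|\le K-1$. By~\eqref{kraft}, at most $M/L$ routes have cost below $H-\log L$. If a route has larger cost and too few such passages, then its other passages cost at least $L/4$. So Lemma~\ref{stable}(b) gives
\begin{equation}\label{ordinary}
\#\{a\in\cE:\ a\text{ is not ordinary}\}\le Me^{-K/2}.
\end{equation}

Fix $R\le H+\log L$, and let $\cA$ be the set of ordinary routes with $R-1<\lambda(a)\le R$. It is closed under reversal, and its members satisfy
\[
\ell(a)\le H+3\log L\le2L .
\]
Our aim is to bound $|\cA|$, uniformly in $K$ and $R$.

For a stem $h$, let $f(h)$ be the total cost of its turns. Let $b_y(h)$ be the cost of following $h$ backwards under~\eqref{rule}, starting from position $y$ on its last side. Let $z$ be the shear of that side, and put $b(h)=b_z(h)$. We say that $h$ is \emph{central} if $|\xi(h)|\le K$. We say that it is \emph{regular} if
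\begin{enumerate}
\item[(R1)] $|x(h)|\le K+1$ and $|\eps(x(h))|\le1$, and
\item[(R2)] $|b_y(h)-b(h)|\le6K$ whenever $|y-z|\le K+3$.
\end{enumerate}
Under (R1), either turn after $h$ leads to a position within $K+3$ of the shear of the exit side. So for any two regular stems at different gates of a triangle, putting $\tau=\frac12(f+b)$, we have
\begin{equation}\label{additive}
\ell(h\bar k)=f(h)+b(k)+O(K),\qquad\lambda(h\bar k)=\tau(h)+\tau(k)+O(K).
\end{equation}

\begin{lemma}\label{regular}
Among the passages $(h,k)$ of $\cA$, the following are negligible in number:

(a) those with $\min(|x(h)|,|\xi(h)|)\le K$ and $|x(h)-\xi(h)|>1$;

(b) those for which $h$ and $k$ are both central but not both regular.
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{ideal} and~\eqref{mincost}. Together with Lemma~\ref{stable}(a), it shows that negligibly many passages have a central stem $h$ violating (R1). By reversal, it remains to count the passages for which $h$ satisfies (R1) and $k$ violates (R2).

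Let $z$ be the shear of the exit side and let $J=[z-K-3,z+K+3]$. The route starts along $\bar k$ at some position $y_0\in J$. Put $T=5\log L$. Let $\omega$ be the shortest initial part of $\bar k$ whose cost from $y_0$ is at least $T$, or all of $\bar k$ if there is none. Let $J_\omega$ be the image of $J$ under the rule~\eqref{rule} along $\omega$. We discard two kinds of passages.

First, discard the passage if the sum of $\zeta$ over the turns in $\omega$ exceeds $1$. By~\eqref{mincost}, a given turn of a route lies in $\omega$ for $O(Te^K)$ of its passages satisfying (R1). So Lemma~\ref{stable}(a) shows that negligibly many passages are discarded.

Second, discard it if $\omega$ has cost at least $T$ and $|J_\omega|>1/L$. Since $\alpha(x)-\beta(x)=x$, the lengths of the two images of an interval under~\eqref{rule} add up to its length. Given $h$ and the turn after it, the possible words $\omega$ form a prefix-free family. So at most $L|J|$ of them have $|J_\omega|>1/L$. By Kraft's inequality, the discarded passages with first stem $h$ satisfy
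\[
\sum e^{-\ell(h\bar k)}\le2L|J|\,e^{-T}e^{-f(h)} .
\]
Sort the stems with (R1) and $f(h)\le2L$ by the number of their initial parts that satisfy (R1). By~\eqref{mincost} this gives $O(Le^K)$ prefix-free families, so $\sum_he^{-f(h)}=O(NLe^K)$. As $e^{\ell(a)}\le L^3M/N$ on $\cA$, the number of passages discarded is $O(MKe^KL^5e^{-T})$. This is negligible.

For a remaining passage, take $y\in J$ and follow $\bar k$ from both $y$ and $y_0$. The maps in~\eqref{rule} are $1$-Lipschitz, so the two positions stay within $2K+6\le\log L$ of each other. By~\eqref{contract}, the two costs along $\omega$ differ by at most $2K+8$. After $\omega$ the positions are within $1/L$, so corresponding costs differ by a factor of at most $e^{1/L}$. This adds at most $2L(e^{1/L}-1)\le3$. Thus $|b_y(k)-b_{y_0}(k)|\le3K$ for all $y\in J$, which implies (R2).
\end{proof}

The next lemma is a form of arithmetic coding. Given a stem $h$, divide $[0,1]$ into a left and a right part, in proportion to the ideal probabilities of the next turn, and keep subdividing in the same way. Each sequence $\omega$ of turns after $h$ receives an interval $I_\omega$ whose length is its ideal probability. For a passage $(h,k)$, define $U=U(h,k)$ by
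\[
\frac1U=1+e^{\xi(h)}\big(1+e^{\xi(k)}\big)\quad\text{(left turn)},\qquad
\frac1{1-U}=1+e^{-\xi(h)}\big(1+e^{-\xi(k)}\big)\quad\text{(right turn)}.
\]

\begin{lemma}\label{coding}
If the route $h\bar k$ continues after $h$ with the turns $\omega$, then $U(h,k)\in I_\omega$. If $h$ is central, then for each of the two turns there is an interval $I\subset[0,1]$ of length at least $5e^{-2K}$ with the following property: whenever $U(h,k)\in I$, the passage makes that turn and $k$ is central.
\end{lemma}

\begin{proof}
Let $p=1/(1+e^{\xi(h)})$ be the ideal probability of turning left. Clearly $U<p$ for a left turn and $U>p$ for a right turn. Suppose that there is a next passage $(h',k')$, and let $z$ be the shear of the side between the two. The stem $k$ extends $k'$ by one turn. Whichever turn this is, the ideal rule gives
\[
U':=U(h',k')=\frac1{1+e^{\xi(h')+\xi(k)-z}} .
\]
If $(h,k)$ turns left, then $e^{\xi(h')-z}=1-p$, and so $U=pU'$. If it turns right, then $e^{\xi(h')-z}=1/p$, and so $1-U=(1-p)(1-U')$. The first claim follows by induction.

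For a left turn, let $I$ be the range of $U$ as $\xi(k)$ runs over $[-1,1]$. With $u=e^{-\xi(h)}\in[e^{-K},e^K]$, its length is
\[
\frac{u(e-e^{-1})}{(u+1+e)(u+1+e^{-1})}\ge\frac{2u}{(u+4)^2}\ge\frac{2e^{-K}}{25}\ge5e^{-2K}.
\]
The right turn is symmetric.
\end{proof}

Let $d(h)$ be the number of routes in $\cA$ that begin with $h$. From now on we only consider stems with $d(h)>0$. A central stem $h$ is \emph{rich} if it is regular and, for each of the two turns, at least $e^{-2K}d(h)$ of the routes $h\bar k\in\cA$ make that turn and have $k$ central and regular.

\begin{lemma}\label{rich}
The sum of $d(h)$ over the central stems that are not rich is negligible.
\end{lemma}

\begin{proof}
Let $\nu_h$ be the uniform distribution on the routes of $\cA$ that begin with $h$. Let $D_1(h)$ be the relative entropy of the next turn under $\nu_h$ with respect to the ideal walk. Write $h_a$ for the initial stem of $a$, with no turns. The sum of the logarithms along each route telescopes, giving
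\[
\sum_hd(h)D_1(h)=\sum_{a\in\cA}\big(\ell_0(a)-\log d(h_a)\big).
\]
There are $N$ initial stems, so convexity gives $\sum_a\log d(h_a)\ge|\cA|\log(|\cA|/N)\ge|\cA|H-M$. By~\eqref{ideal}, $\sum_a\ell_0(a)$ exceeds $|\cA|(H+3\log L)$ by at most a negligible amount. So $\sum_hd(h)D_1(h)$ is negligible.

For central $h$, stop the continuation after $h$ when its ideal cost reaches $2K$ or when it leaves through the boundary. For the ideal walk, we count never stopping as one more outcome. Let $D(h)$ be the relative entropy of the stopped continuation under $\nu_h$ with respect to the ideal walk. By the chain rule, $d(h)D(h)$ is the sum of $d(h')D_1(h')$ over the stems $h'$ reached from $h$ at ideal cost less than $2K$, including $h$ itself. By~\eqref{mincost}, each $h'$ occurs for $e^{O(K)}$ central stems $h$. Hence $\sum_{h\text{ central}}d(h)D(h)$ is negligible. Also by~\eqref{mincost},
\[
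\sum_{h\text{ central}}d(h)\le e^{K+2}\sum_{a\in\cA}\ell_0(a)=O(e^KML).
\]

Let $\Delta(h)$ be the sum of three terms:
\begin{enumerate}
\item the total variation distance between the two laws of the stopped continuation;
\item the $\nu_h$-probability of reaching the boundary at ideal cost less than $2K$;
\item the $\nu_h$-probability that $k$ is central but $h$ and $k$ are not both regular.
\end{enumerate}
Then $\sum_{h\text{ central}}d(h)\Delta(h)$ is negligible. For the first term, use Pinsker's inequality and Cauchy--Schwarz. For the second, note that by~\eqref{mincost} each route is counted $e^{O(K)}$ times. For the third, use Lemma~\ref{regular}(b).

By Markov's inequality, it now suffices to show that $h$ is rich if $\Delta(h)\le e^{-2K}$. Take an interval $I$ from Lemma~\ref{coding}. A continuation $\omega$ of ideal cost at least $2K$ has $|I_\omega|\le e^{-2K}$. So with probability at least $|I|-2e^{-2K}$, the ideal walk either never reaches ideal cost $2K$, or stops with $I_\omega\subset I$. It follows that, with $\nu_h$-probability at least
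\[
|I|-2e^{-2K}-\Delta(h)\ge e^{-2K},
\]
we have $U(h,k)\in I$ and both $h$ and $k$ are regular. Thus $h$ is rich.
\end{proof}

\begin{lemma}\label{splice}
There are absolute constants $C_1,\delta>0$ such that
\[
|\cA|\le M\big(e^{C_1K+R-H-\log L}+L^{-\delta}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of passages $(h,k)$ of $\cA$ with both stems rich. It is closed under reversal. The routes of $\cA$ are ordinary, so Lemma~\ref{regular}(a) gives $\sum_{h\text{ central}}d(h)\ge|\cA|L/(4K)$, up to a negligible error. By Lemma~\ref{rich}, the same holds for the sum over rich stems. For each rich $h$, at least $e^{-2K}d(h)$ passages $(h,k)$ have $k$ central. By Lemma~\ref{rich} again, negligibly many of all these passages have $k$ not rich. Hence, for some $\delta_1>0$,
\begin{equation}\label{many}
|\mathcal P|\ge\frac{e^{-2K}}{4K}|\cA|L-ML^{1-\delta_1}.
\end{equation}

Let $(h,k)\in\mathcal P$. Since $k$ is rich, there are at least $e^{-2K}d(k)$ regular stems $h^*$ at the third gate of the triangle with $k\bar h^*\in\cA$. Call such a pair $(h,h^*)$ \emph{twins}. Both $h\bar k$ and $k\bar h^*$ lie in $\cA$, so~\eqref{additive} gives
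\[
\tau(h^*)=\tau(h)+O(K),\qquad\lambda(h\bar h^*)=2\tau(h)+O(K).
\]

A given route $a^*$, which need not lie in $\cE$, can be written as $h\bar h^*$ with twins $(h,h^*)$ in only $e^{O(K)}$ ways. Indeed, \eqref{additive} applied to $a^*$ and its reverse gives
\[
f(h)-f(h^*)=\tau(h)-\tau(h^*)+\tfrac12\big(\ell(a^*)-\ell(\bar a^*)\big)+O(K).
\]
So the left side lies in an interval of length $O(K)$ that depends only on $a^*$. By~\eqref{mincost}, it increases by at least $e^{-K-2}$ from one such decomposition to the next.

Each pair of twins $(h,h^*)$ arises from at most $d(h)$ stems $k$. Therefore, by~\eqref{kraft},
\[
\sum_{(h,k)\in\mathcal P}\frac{d(k)}{d(h)}e^{-2\tau(h)}\le e^{2K}\sum_{\text{twins}}e^{-2\tau(h)}\le e^{O(K)}\sum_{a^*}e^{-\lambda(a^*)}\le e^{O(K)}N .
\]
On the left, pair $(h,k)$ with $(k,h)$. The geometric mean of their two terms is $e^{-\tau(h)-\tau(k)}=e^{-R+O(K)}$. Hence $|\mathcal P|\le e^{O(K)}Ne^R$. Compare with~\eqref{many} and recall that $N=Me^{-H}$.
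\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{core}]
Put $R_0=H+\log L$, and let $P(j)$ be the proportion of routes in $\cE$ with $\lambda\le R_0-j$. Apply Lemma~\ref{splice} to $R=R_0-(C_1+1)K-i$ for $i=0,1,2,\dots$. Only $O(\log L)$ of these classes contain ordinary routes. With~\eqref{ordinary}, we obtain
\[
P((C_1+1)K)=O(e^{-K/2})\qquad\text{for }K_0\le K\le2\log\log L .
\]
In particular, $P(j)=O(1/\log L)$ for $j\ge2(C_1+1)\log\log L$. We also have $P(j)\le Le^{-j}$ by~\eqref{kraft}, which we use for $j\ge2\log L$. Together these bounds give $\int_0^\infty P(j)\,dj=O(1)$.

So the mean of $\lambda$ over $\cE$, which equals the mean of $\ell$, is at least $R_0-O(1)$. Lemma~\ref{budget} now yields
\[
\frac L2+\frac{\mu^2}{2L}\ge L+2\log L-O(1),
\]
and hence $\mu\ge L+2\log L-O(1)$.
\end{proof}

The general case follows by sampling vertices, as in the probabilistic proof of the planar crossing lemma~\cite{AZ}.

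\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Lambda$ be large and put $L=\log(m/g)$.

\textbf{Case 1: $n\le g/L$.} Then $\Lambda=L+2\log L$, and Proposition~\ref{core} applies.

\textbf{Case 2: $n>g/L$.} Then $\Lambda=\log(mg/n^2)=L+2\log(g/n)$, and $g\ge e^\Lambda$. If $n\le g$ then $\Lambda\ge L$, so in all cases $n\ge g/\Lambda$. Put
\[
n_0=\lfloor g/\Lambda\rfloor,\qquad m_0=\lceil ge^\Lambda/\Lambda^2\rceil .
\]
We claim that every graph $G'$ with $n_0$ vertices and any number $m'$ of edges satisfies
\begin{equation}\label{linear}
2\pi\sqrt{g\,\Cr_g(G')}\ge m'(\Lambda-O(1))-4m_0 .
\end{equation}
Suppose that $m'=m_0e^{-y}$ with $y\ge0$, so that $m'y\le m_0$. If $y\le\Lambda/4$, then $\log(m'/g)$ lies in $[\Lambda/2,\Lambda]$, and Proposition~\ref{core} gives the lower bound $m'(\Lambda-y-O(1))$. If $y>\Lambda/4$ or $m'=0$, the right side of~\eqref{linear} is negative. If $m'>m_0$, keep $m_0$ random edges and use the case $y=0$. This proves the claim.

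Now let $G'$ be induced by $n_0$ random vertices of $G$. The expectation $\bar m$ of its number of edges is at least $m(n_0/n)^2(1-1/n_0)$, which is at least $m_0/2$. By Jensen's inequality and~\eqref{linear},
\[
\Big(\frac{n_0}n\Big)^22\pi\sqrt{g\,\Cr_g(G)}\ge\mathbb E\Big[2\pi\sqrt{g\,\Cr_g(G')}\Big]\ge\bar m\,(\Lambda-O(1)).
\]
Since $n_0\ge\Lambda$, the theorem follows.
\end{proof}

\section{The upper bound}

The notation of Section 3 is not used here. Our building blocks are the congruence surfaces of Buser and Sarnak~\cite{BS}; see also~\cite{KSV}. For each large prime $p$, they give a closed orientable hyperbolic surface of genus $\gamma=\Theta(p^3)$ whose systole is at least $\frac43\log\gamma-O(1)$. With Bertrand's postulate, this gives the following.

\begin{lemma}\label{surface}
For every large $R$, there is a closed orientable hyperbolic surface with genus $\Theta(e^{0.9R})$ and systole greater than $1.2R$.
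\end{lemma}

\begin{proposition}\label{clique}
Let $m=\binom n2\ge3g$ and $\Lambda'=\log\min\{g,(m/g)\log^2(m/g)\}$. Then
\[
\Cr_g(K_n)\le\frac{m^2}{4\pi^2g}(\Lambda'+O(1))^2 .
\]
\end{proposition}

\begin{proof}
\textbf{Reductions.} We may assume that $\Lambda'$ is large. Indeed, for bounded $g$ the bound $O(m^2)$ is trivial. For large $g$ and bounded $m/g$, we use a drawing in genus $\lfloor g/C'\rfloor$, where $C'$ is a large constant.

We may also assume that $n\le g^2$. For $n\ge n_0=g^2$ we have $\Lambda'=\log g$. Map the vertices of $K_n$ independently at random to those of an optimal drawing of $K_{n_0}$. Place each vertex near its image and draw each edge alongside its image, using straight segments in small disks around the vertices. Two edges cross at most twice in these disks, and only if their images share a vertex. The expected number of crossings is at most
\[
m^2\binom{n_0}2^{-2}\Cr_g(K_{n_0})+O(m^2/n_0).
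\]
So the case $n=n_0$ implies the case $n>n_0$.

\textbf{Parameters.} Put $k=\lceil g/(n\Lambda')\rceil$ and $R=\log(g/k^2)$. Then $e^R=\Theta(\min\{g,(m/g)\Lambda'^2\})$. The definition of $\Lambda'$ gives $(m/g)\Lambda'^2\ge e^{\Lambda'}$, and the two sides agree up to a constant factor when $\Lambda'<\log g$. Thus $R=\Lambda'+O(1)$. Since $nk\ge g/\Lambda'$ and $n\le g^2$, we also have
\begin{equation}\label{sizes}
\frac nk=\frac{nk}ge^R\ge e^{0.9R},\qquad\frac mg\le e^{4R}.
\end{equation}
Let $\gamma$ be the genus of the surface in Lemma~\ref{surface}. Let $X$ be the disjoint union of $c=\lfloor(1-4/R)g/\gamma\rfloor$ copies of that surface. Then $c=\Theta(k^2e^{0.1R})$, and the area of $X$ is $A=4\pi g(1-O(1/R))$. We may attach up to $4g/R$ tubes to $X$ without exceeding genus $g$.

\textbf{The drawing.} For each vertex independently, choose $k$ distinct components of $X$ at random and a uniform point in each. These are the \emph{ports} of the vertex. At the end we identify the ports of each vertex, which takes $n(k-1)\le g/\Lambda'$ tubes. Choose $J=\lfloor g/R\rfloor$ further pairs $(p_i,q_i)$ of independent uniform points, and attach tube number $i$ along tiny disks around $p_i$ and $q_i$.

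A \emph{leg} is a geodesic segment of length at most $0.6R$ that starts at a port. By the systole bound, a point is reached by at most one leg from a given vertex, two legs cross at most once, and legs from the same vertex do not cross.

Orient the edges of $K_n$. Tube $i$ is \emph{available} to $e=uv$ if there are legs from $u$ to $p_i$ and from $v$ to $q_i$ of total length at most $1.01R$. Let $\rho_e(i)$ be this total length, or $\infty$ if the tube is not available. For $r\le1.01R$, the probability that $\rho_e(i)\le r$ is
\[
\Phi(r)=\Big(\frac{2\pi k}A\Big)^2\iint_{\substack{0\le y,y'\le0.6R\\ y+y'\le r}}\sinh y\,\sinh y'\,dy\,dy' .
\]
This remains true conditionally on the ports, and also conditionally on $(p_i,q_i)$. For $R\le r\le1.01R$ the integral is $\Theta(Re^r)$, so
\begin{equation}\label{tail}
J\Phi(r)=\Theta(e^{r-R}).
\end{equation}

Draw $e$ along its two legs through the available tube that minimizes $\rho_e(i)$. Coinciding legs are drawn in parallel, and two edges cross at most once inside a tube. If no tube is available, draw $e$ through a new tube of its own, without crossings. By~\eqref{tail} this happens with probability $\exp(-\Omega(e^{0.01R}))$. By~\eqref{sizes} and Markov's inequality, with probability at least $1-1/R$ we need at most $g/R$ new tubes. On this event the total genus is at most $g$.

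It remains to bound the expected number of crossings. Self-crossings can be removed, so consider two different edges $e=uv$ and $f=u'v'$. There are $O(n^3)$ adjacent pairs.

\textbf{Case 1: $e$ and $f$ use the same tube.} They then cross at most five times. If they are disjoint, $\rho_e(i)$ and $\rho_f(i)$ are independent. No other tube may be better for the edge with the larger value. So this case has probability at most
\[
J\int_0^1\!\!\int_0^1(1-\max(y,y'))^{J-1}\,dy\,dy'\le\frac2J=O(R/g).
\]
If they are adjacent, the tube must be available to $e$, and the vertex of $f$ outside $e$ must have a leg to it. This has probability $O(J\Phi(1.01R)\cdot ke^{0.6R}/g)=O(ke^{0.61R}/g)$. By~\eqref{sizes}, Case 1 contributes $O(m^2R/g)$ in total.

\textbf{Case 2: $e$ and $f$ use tubes $i\ne j$.} Condition on $\rho_e(i)=r$ and $\rho_f(j)=r'$. The ports keep their distribution, and the lengths of the four legs are independent of them. Each leg starts at a uniformly chosen port of its vertex, in a uniform direction, independently of the others. By~\eqref{poincare}, the expected number of crossings between the two candidate paths is at most $2rr'/(\pi A)$.

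Call $e$ and $f$ \emph{close} if $u,u'$ have ports in a common component and so do $v,v'$. If they are not close, no tube is available to both. The probability that none of the other $J-2$ tubes is preferred by either edge is then
\[
(1-\Phi(r)-\Phi(r'))^{J-2}\le(1-\Phi(r))^{J-2}(1-\Phi(r'))^{J-2}.
\]
So the expected number of crossings, on the event that $e$ and $f$ are not close, is at most
\[
\frac2{\pi A}\cdot\frac J{J-1}\Big((J-1)\int_0^{1.01R}r\,(1-\Phi(r))^{J-2}\,d\Phi(r)\Big)^2\le\frac{(R+O(1))^2}{2\pi^2g}.
\]
Here the expression in parentheses is the expectation of the least of $J-1$ independent values of $\rho_e$, restricted to the event that it is finite. By~\eqref{tail}, it is at most $R+\int_R^{1.01R}(1-\Phi)^{J-1}=R+O(1)$.

For close pairs, we count the crossings between all available candidate paths. By~\eqref{tail}, their expected number for any pair of edges is $O(e^{0.02R}R^2/g)$. By~\eqref{sizes}, adjacent pairs therefore contribute $O(m^2/g)$ in total. Suppose that $e$ and $f$ are disjoint. Whether a given leg of $e$ crosses a given leg of $f$ is independent of the ports of the other vertex of $e$, even given the ports of $f$. Closeness requires that vertex to share a component with a specified vertex of $f$, which has conditional probability at most $k^2/c=O(e^{-0.1R})$. So disjoint close pairs also contribute $O(m^2/g)$.

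Summing over the at most $m^2/2$ pairs of edges, the expected number of crossings is at most $\frac{m^2}{4\pi^2g}(R+O(1))^2$. Conditioning on the event that the genus is at most $g$ multiplies this by at most $1+O(1/R)$, which preserves the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
The hypotheses give $m\ge n$ and $\Lambda\ge0$. Put
\[
s=\min\{n,\lceil4m/n\rceil+1\},\qquad r=\lfloor n/s\rfloor,\qquad g'=\lfloor g/r\rfloor .
\]
Then $2m/n\le s\le6m/n$. The union of $r$ disjoint copies of $K_s$ has $m'$ edges, with $m\le m'\le3m$. Moreover $g/r\ge2mg/n^2\ge2e^\Lambda$. It follows that
\[
g'=\Theta(mg/n^2),\qquad\frac mg\le\frac1{g'}\binom s2\le\frac{6m}g,\qquad rg'\ge g(1-e^{-\Lambda}/2).
\]
Apply Proposition~\ref{clique} to each clique in genus $g'$, where $\Lambda'=\Lambda+O(1)$, and take the connected sum. The resulting drawing has at most
\[
\frac{m'^2}{4\pi^2rg'}(\Lambda+O(1))^2=\frac{m'^2}{4\pi^2g}(\Lambda+O(1))^2
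\]
crossings. Keep $m$ random edges, and add isolated vertices and handles as needed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{complete}]
For $K_n$ we have $\Lambda=\Lambda'+O(1)=O(\log n)$, so we may replace $m$ by $n^2/2$ in Theorem~\ref{main} and Proposition~\ref{clique}. The two terms in the minimum defining $\Lambda'$ have the same order when $g=n\log n$. The first increases with $g$ and the second decreases, which gives the two formulas.

If $m\ge\eta n^2$, place $G$ in an optimal drawing of $K_n$ by a random bijection of the vertices. For $n\ge4$, the expected number of crossings is at most $\frac{m^2}2\Cr_g(K_n)/\big(3\binom n4\big)$. Proposition~\ref{clique} then gives the upper bound, and Theorem~\ref{main} gives the lower bound.
\end{proof}

\end{document}
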